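\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Random Siegel domains and commutativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A neutral random system of holomorphic germs is stable exactly when it is conjugate to a system of unitary maps. We study the resulting domains of stability when the germs come from automorphisms of a complex manifold. The semisimple part of the rotation group of a relatively compact Siegel domain always extends across the boundary, and on a compact manifold it acts globally. It follows that on a K3 surface, or on any compact K\"ahler manifold with vanishing first Chern class, a random product of automorphisms is almost surely nowhere normal, unless the automorphisms generate a virtually abelian group. In particular every non-elementary group of automorphisms of a K3 surface has empty Fatou set. The same method shows that germs with semisimple rotation group have no small divisor problem.
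\end{abstract}

\section{Introduction}

Guerini and Peters \cite{GP} solved the stability problem for neutral random germs as follows:

\medskip

\emph{Choose germs $f_1,f_2,\dots$ of $(\C^m,0)$ independently, with a compactly supported law whose Lyapunov indices are all zero. The compositions $f_n\circ\dots\circ f_1$ are almost surely normal near $0$ precisely when a single change of coordinates makes every germ in the support linear and unitary.}

\medskip

For germs, any subgroup of $U(m)$ can appear in this statement. We ask what remains possible for globally defined maps, and we find that stability forces commutativity. The answer is most complete on Calabi--Yau manifolds, where no fixed point needs to be assumed.

\begin{theorem}\label{thm:CY}
Let $X$ be a connected compact K\"ahler manifold with $c_1(X)=0$ in $H^2(X,\mathbb R)$. Every subgroup of $\Aut(X)$ that is not virtually abelian has empty Fatou set. Moreover, if the support of a probability measure $\nu$ on $\Aut(X)$ generates such a subgroup, then almost surely the random compositions $f_n\circ\dots\circ f_1$ are not normal near any point of $X$.
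\end{theorem}

For example, take two automorphisms of a K3 surface that generate a non-abelian free group, and compose them according to coin tosses. Almost surely the Julia set of the sequence is the whole surface. Some hypothesis on the group is necessary, since McMullen \cite{Mc} constructed K3 automorphisms of positive entropy with Siegel disks.

\medskip

We use the notation of \cite{GP}. The sequence $\omega=(f_n)$ has law $\mu=\nu^{\mathbb N}$, and we write $f^n_\omega=f_n\circ\dots\circ f_1$ and $\mathcal F_\omega=\{f^n_\omega\}$. A \emph{Siegel domain} of a group $\Gamma\subset\Aut(X)$ is an invariant domain $U$ on which $\Gamma$ has compact closure $K\subset\Aut(U)$. The \emph{rotation group} $K$ is a Lie group. Its \emph{semisimple part} is $H=[K^0,K^0]$, where $K^0$ is the identity component. By the theorem of Guerini and Peters, every stable neutral fixed point lies in a Siegel domain. Our main result says that the boundary of the domain cannot stop the action of $H$.

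\begin{theorem}\label{thm:main}
Let $\Gamma$ be a group of automorphisms of a connected complex manifold $X$, and let $U$ be a Siegel domain of $\Gamma$ that is relatively compact in $X$. Then the semisimple part $H$ of the rotation group extends to a group of automorphisms of a connected neighborhood of $\overline U$. If $X$ is compact, then $H$ extends to a group of automorphisms of $X$.
\end{theorem}

No assumption is made on the regularity of $\partial U$, on the number of generators, or on the arithmetic of the rotations.

\begin{corollary}\label{cor:main}
Suppose that $\Gamma\subset\Aut(X)$ has a Siegel domain $U$.
\begin{enumerate}
\item[a.] If $X$ is compact, the image of $\Gamma$ in $\Aut(X)/\Aut^0(X)$ is virtually abelian. In particular $\Gamma$ acts on the cohomology of $X$ through a virtually abelian group.
\item[b.] If $X$ is Stein and $U$ is a relatively compact component of the Fatou set of $\Gamma$, then $\Gamma$ is virtually abelian.
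\end{enumerate}
\end{corollary}

A group of automorphisms of a compact K\"ahler surface is called \emph{non-elementary} if its action on cohomology contains a non-abelian free group. By part a, such a group has no Siegel domain, on rational surfaces as well.

\medskip

Random holomorphic iteration goes back to Forn\ae ss and Sibony \cite{FS} and was developed further by Sumi \cite{Su}. For automorphisms of compact surfaces the theory is due to Cantat and Dujardin \cite{CD1,CD2}. Their strongest results concern groups that contain a parabolic automorphism, whose twisting along an elliptic fibration rules out normality. As far as we know, it was open whether a non-elementary group of K3 automorphisms without parabolic elements can have a non-empty Fatou set. For the groups acting on affine cubic surfaces of Markoff type, Rebelo and Roeder \cite{RR} showed that bounded Fatou components have cyclic stabilizers when the parameters avoid an exceptional set. Close to an isometric action on a sphere, Dolgopyat and Krikorian \cite{DK} related the vanishing of Lyapunov exponents to simultaneous linearization. Their theorem is perturbative, which Theorem \ref{thm:main} is not.

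Theorem \ref{thm:main} can be compared with a theorem of Herman \cite{He}. In dimension one, the linearization of a Siegel disk with Diophantine rotation number extends across the boundary as soon as the map is univalent near the closure of the disk. For a single automorphism in higher dimension nothing of the kind is true: H\'enon maps have bounded Siegel domains with Diophantine rotation vectors. Non-commutativity thus gives an extension that no arithmetic condition gives.

Non-commutativity also removes the small divisors from the local problem. For commuting germs, formal linearizability implies linearizability under Brjuno-type conditions \cite{Bi,Ra}, and some arithmetic condition is needed \cite{PM}. In the semisimple case none is needed.

\begin{theorem}\label{thm:local}
Let $\Gamma$ be a group of germs of biholomorphisms of $(\C^m,0)$ with unitary differentials. Suppose that the closure $K\subset U(m)$ of the group of differentials has semisimple identity component. If $\Gamma$ is formally linearizable, then it is holomorphically linearizable.
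\end{theorem}

For such linear parts, the stability of a neutral random system is therefore decided by the formal series alone.

\medskip

Here is the idea behind Theorem \ref{thm:main}, in the case of a free group acting on a ball through a dense subgroup of $SU(2)$. The invariant measures on concentric spheres accumulate on an invariant measure carried by $\partial U$. We show that the Lyapunov exponents of the simple random walk vanish for this measure. Near a typical boundary point, exponentially many words then have subexponential distortion, so some of them almost coincide. Their quotients are close to the identity on a ball \emph{centered on $\partial U$}. Every small element of $SU(2)$ is an infinite product of iterated commutators of these quotients, and the product converges on a smaller ball with the same center. This extends the action across the boundary.

Several ingredients are borrowed. The pigeonhole argument for groups with subexponential derivatives is modeled on Hurtado, Kocsard and Rodr\'iguez-Hertz \cite{HKR}. Convergence of iterated commutators of analytic maps is due to Ghys \cite{Gh}. The approximation of elements of $H$ by commutators is the Solovay--Kitaev scheme \cite{DN}, which Dolgopyat \cite{Do} used to estimate spectral gaps. The free groups in section \ref{sec:free} are analogues of the strongly dense subgroups of \cite{BGGT}.

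Section \ref{sec:siegel} contains background on Siegel domains and reduces random normality to their existence. Section \ref{sec:neutral} produces elements close to the identity, and section \ref{sec:SK} studies their products. Theorem \ref{thm:main} and its consequences are proved in section \ref{sec:proof}. Section \ref{sec:local} treats germs and ends with two open problems.

\section{Siegel domains}\label{sec:siegel}

Throughout, $X$ is a connected complex manifold of dimension $m$, and spaces of holomorphic maps carry the compact-open topology. A family of maps from an open set $W$ to $X$ is \emph{normal} if it is relatively compact in $\Hol(W,X)$. Thus convergence to infinity is not allowed. The \emph{Fatou set} of a family is the largest open set on which it is normal. We write $\B_r$ for the ball of radius $r$ about the origin of $\C^m$, and $[g,g']=gg'g^{-1}g'^{-1}$.

\begin{definition}
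A \emph{Siegel domain} of a group $\Gamma\subset\Aut(X)$ is a non-empty, connected, $\Gamma$-invariant open set $U$ such that the closure $K$ of $\Gamma|_U$ in $\Aut(U)$ is compact.
\end{definition}

By the theorem of Bochner and Montgomery \cite{BM}, $K$ is a Lie group acting smoothly on $U$. Each element of its Lie algebra therefore defines a holomorphic vector field on $U$. By the identity principle we may regard $\Gamma$ as a dense subgroup of $K$. The subgroup $\Gamma\cap K^0$ has finite index in $\Gamma$ and is dense in $K^0$. Its commutator subgroup is dense in the compact connected semisimple group $H=[K^0,K^0]$. Hence $\Gamma\cap H$ is dense in $H$, and $\Gamma$ is virtually abelian whenever $H$ is trivial.

The following lemma is standard.

\begin{lemma}\label{lem:compact}
Let $S\subset\Aut(X)$ be a semigroup that is normal on an open set $W$, with $s(W)\subset W$ for all $s\in S$. Let $\overline S$ be its closure in $\Hol(W,X)$. Suppose that no element of $\overline S$ has identically vanishing Jacobian on a component of $W$. Then $\overline S$ is a compact subgroup of $\Aut(W)$.
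\end{lemma}

\begin{proof}
Let $k=\lim s_n\in\overline S$. By Hurwitz's theorem the Jacobian of $k$ has no zeros. So if $V\subset W$ is a neighborhood of $x$, then $s_n(V)$ contains a fixed neighborhood of $k(x)$ for large $n$. It follows that $k(W)\subset W$ and that $k$ is injective. Thus $\overline S$ is a compact semigroup of injective self-maps of $W$.

Choose $n_j$ with $n_{j+1}-n_j\ge2$, such that $k^{n_j}\to k_1$ and $k^{n_{j+1}-n_j-1}\to k_2$. Then $k_1\circ k\circ k_2=k_1$, and hence $k\circ k_2=\id$. So $k$ is invertible, with inverse in $\overline S$.
\end{proof}

\begin{corollary}\label{cor:component}
\begin{enumerate}
\item[a.] If $U$ is a Siegel domain of $\Gamma$, then so is the component $U'$ of the Fatou set of $\Gamma$ that contains $U$. The two rotation groups are identified by restriction.
\item[b.] If a semigroup $S\subset\Aut(X)$ preserves a smooth volume form, then every component of its Fatou set is a Siegel domain for a finite index subgroup of the group generated by $S$.
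\end{enumerate}
\end{corollary}

\begin{proof}
For a, apply the lemma to $W=U'$. The limit maps restrict to automorphisms of $U$, so they are non-degenerate. By the identity principle they are determined by these restrictions.

For b, let $W$ be the Fatou set of $S$, which is forward invariant. The limit maps preserve the volume form, so the lemma applies. The group generated by $S$ then preserves $W$ and acts on it through the compact group $\overline S$. The stabilizer of a component of $W$ is open in $\overline S$, and therefore has finite index.
\end{proof}

The next lemma is a variant, without a fixed point, of the trapping argument in \cite[Section 4]{GP}.

\begin{lemma}\label{lem:random}
Let $\nu$ be a probability measure on $\Aut(X)$, and suppose that the semigroup $S_\nu$ generated by $\supp(\nu)$ preserves a smooth volume form. If $S_\nu$ has empty Fatou set, then almost surely $\mathcal F_\omega$ has empty Fatou set.
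\end{lemma}

\begin{proof}
Let $B$ range over a countable base of coordinate balls of $X$, and $O$ over a countable base of $\Hol(B,X)$. Let $V$ range over the sets of positive measure in a countable base of $\Aut(X)$. By L\'evy's conditional Borel--Cantelli lemma, almost every $\omega$ has the following property for all $B,O,V$: if $f^n_\omega|_B\in O$ for infinitely many $n$, then for infinitely many $n$ we have both $f^n_\omega|_B\in O$ and $f_{n+1}\in V$.

Fix such an $\omega$ and suppose that $\mathcal F_\omega$ is normal on some $B$. The set $\mathcal L$ of limits of subsequences of $f^n_\omega|_B$ is compact and non-empty. Given $\varphi\in\mathcal L$ and $g\in\supp(\nu)$, there are $n_j\to\infty$ with $f^{n_j}_\omega|_B\to\varphi$ and $f_{n_j+1}\to g$. Hence $g\circ\varphi\in\mathcal L$, and by induction $S_\nu\circ\varphi\subset\mathcal L$. Since $\varphi$ preserves volume, it is a local biholomorphism. So $S_\nu$ is normal on $\varphi(B)$, a contradiction.
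\end{proof}

\section{Neutral invariant measures}\label{sec:neutral}

In this section $\Gamma\subset\Aut(X)$ is a free group on two generators. The measure $\nu$ is uniform on the generators and their inverses. We fix a Hermitian metric on $X$.

\begin{definition}
A $\Gamma$-invariant probability measure $\sigma$ on $X$ with compact support is \emph{neutral} if, for $\mu\times\sigma$-almost every $(\omega,x)$,
\[
\lim_{n\to\infty}\frac1n\log\Vert df^n_\omega(x)\Vert=\lim_{n\to\infty}\frac1n\log\Vert df^n_\omega(x)^{-1}\Vert=0.
\]
\end{definition}

Let $Y\to X$ be the bundle of complete flags of complex subspaces of the tangent spaces. The first lemma is a form of the classical fact that symmetric triangular cocycles have zero exponents.

\begin{lemma}\label{lem:flags}
Let $\hat\sigma$ be a $\Gamma$-invariant probability measure on $Y$ with compact support. Then its projection to $X$ is neutral.
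\end{lemma}

\begin{proof}
Let $y\in Y$ lie over $x$, and let $\gamma\in\Gamma$. In orthonormal bases adapted to $y$ and $\gamma y$, the matrix of $d\gamma(x)$ is triangular. Let $\tau_i(\gamma,y)$ be the logarithm of the modulus of its $i$-th diagonal entry. This function is continuous in $y$, and
\[
\tau_i(\gamma'\gamma,y)=\tau_i(\gamma',\gamma y)+\tau_i(\gamma,y).
\]

Let $T$ be the left shift. The skew product $(\omega,y)\mapsto(T\omega,f_1y)$ preserves $\mu\times\hat\sigma$. By Kakutani's random ergodic theorem \cite{Ka}, each of its invariant sets agrees up to measure zero with the preimage of a $\Gamma$-invariant set $E\subset Y$. Since $\tau_i(s^{-1},sy)=-\tau_i(s,y)$ and $\nu$ is symmetric,
\[
\int\!\!\int_E\tau_i(s,y)\,d\hat\sigma(y)\,d\nu(s)=0.
\]
Birkhoff's theorem now gives $\tau_i(f^n_\omega,y)=o(n)$ almost everywhere.

Write $df^n_\omega(x)$ as a product of $n$ uniformly bounded triangular matrices. Over any interval of consecutive factors, the product of the $i$-th diagonal entries has modulus $e^{o(n)}$. Each entry of $df^n_\omega(x)$ is a sum of $O(n^{m-1})$ terms. Each term is a product of at most $m$ such diagonal runs and at most $m-1$ off-diagonal entries. Hence $\Vert df^n_\omega(x)\Vert\le e^{o(n)}$. As the determinant has modulus $e^{o(n)}$, the same bound holds for the inverse, and the lemma follows.
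\end{proof}

\begin{proposition}\label{prop:nearid}
Let $\sigma$ be neutral and let $0<\eta<1$. There exist a point $x\in\supp(\sigma)$, a chart identifying a neighborhood of $x$ with $\B_2$ and $x$ with $0$, and non-commuting elements $g_1,g_2\in\Gamma$ such that
\[
|g_i^{\pm1}(z)-z|\le\eta\qquad\text{for } z\in\B_1,\ i=1,2.
\]
\end{proposition}

\begin{proof}
Cover the compact invariant set $\supp(\sigma)$ by finitely many charts. Attach one of them to each point of $\supp(\sigma)$, so that it contains a ball of a fixed radius around that point. We can arrange that in these coordinates the generators and their inverses have uniformly bounded second derivatives on balls of a fixed radius.

Fix $x\in\supp(\sigma)$ at which the limits in the definition of neutrality hold for almost every $\omega$, and center its chart at $x$. Fix $\varepsilon>0$ with $18m^2\varepsilon<\log(2/\sqrt3)$.

Given a word $w=s_n\cdots s_1$, let $A_j$ be the matrix of $d(s_j\cdots s_1)(x)$. Call $w$ \emph{good} if $\Vert A_j^{\pm1}\Vert\le e^{\varepsilon n}$ for all $j\le n$. For large $n$ the random word $f^n_\omega$ is good with probability at least $1/2$. By Kesten's theorem \cite{Ke}, it equals any given element of $\Gamma$ with probability at most $(\sqrt3/2)^n$. So at least $\frac12(2/\sqrt3)^n$ distinct elements are represented by good words. We choose one good word for each of them.

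Good words are almost linear at the scale $r=e^{-4\varepsilon n}$. Indeed, let $|z|<3r$, let $z_j$ be the coordinate of $s_j\cdots s_1(z)$ relative to $s_j\cdots s_1(x)$, and put $u_j=A_j^{-1}z_j$. As long as $|u_j|\le4r$, we have
\[
|u_{j+1}-u_j|\le Ce^{\varepsilon n}|z_j|^2\le16Ce^{3\varepsilon n}r^2=16Ce^{-\varepsilon n}r.
\]
By induction this holds for all $j<n$, once $n$ is large. Writing $A_w=A_n$, we get in the chart attached to $w(x)$
\begin{equation}\label{eq:linear}
w(z)=w(x)+A_w\big(z+o(r)\big),\qquad z\in\B_{3r},
\end{equation}
uniformly over good words as $n\to\infty$.

Now sort the chosen words into classes according to three data:
\begin{enumerate}
\item[i.] the chart attached to $w(x)$;
\item[ii.] the cube containing $w(x)$ in a grid of mesh $e^{-6\varepsilon n}$ in that chart;
\item[iii.] the cube containing $A_w$ in a grid of mesh $e^{-2\varepsilon n}$ in the space of matrices.
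\end{enumerate}
There are $O(e^{(12m+6m^2)\varepsilon n})$ classes. By the choice of $\varepsilon$, for large $n$ one class contains more than $4n+1$ elements.

If $w,w'$ belong to this class, then $A_w^{-1}(w'(x)-w(x))=o(r)$ and $A_w^{-1}A_{w'}=I+o(1)$. By \eqref{eq:linear}, both $A_w^{-1}(w-w(x))$ and $A_w^{-1}(w'-w(x))$ are of the form $\id+o(r)$ on $\B_{3r}$. Therefore $w^{-1}w'=\id+o(r)$ on $\B_r$, and by symmetry the same is true for its inverse.

Fix $w$ and let $w'$ run over the class. We obtain more than $4n+1$ elements $w^{-1}w'$ of length at most $2n$. Pairwise commuting elements of a free group lie in a cyclic subgroup, and a cyclic subgroup has at most $4n+1$ elements of length at most $2n$. So two of our elements do not commute. It remains to rescale the chart by the factor $1/r$.
\end{proof}

\section{Compositions of maps near the identity}\label{sec:SK}

We treat two situations at once. Either $\Gamma\subset\Aut(X)$ and a chart $\B_2\subset X$ is given, or $\Gamma$ is a group of germs of biholomorphisms of $(\C^m,0)$. For $r\le1$ and $g\in\Gamma$ put
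\[
\Vert g\Vert_r=\sup_{z\in\B_r}\max\big(|g(z)-z|,\,|g^{-1}(z)-z|\big).
\]
This number is $+\infty$ by convention, unless $g$ and $g^{-1}$ define holomorphic maps from $\B_r$ to $\B_2$. Part b of the next lemma is the estimate used in \cite{Gh}.

\begin{lemma}\label{lem:ghys}
\begin{enumerate}
\item[a.] If $s=\sum_k\Vert g_k\Vert_r<r$, then $\Vert g_1\cdots g_L\Vert_{r-s}\le s$.
\item[b.] If $0<\delta<r$ and $\Vert g\Vert_r,\Vert g'\Vert_r\le\delta/8$, then $\Vert[g,g']\Vert_{r-\delta}\le4\Vert g\Vert_r\Vert g'\Vert_r/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a follows from the triangle inequality. For b, write $g=\id+u$ and $g'=\id+v$. Given $y\in\B_{r-\delta}$, put $z=g^{-1}g'^{-1}(y)$. The points $z$, $g(z)$ and $g'(z)$ lie in $\B_{r-\delta/2}$. On this ball Cauchy's estimate gives $\Vert du\Vert\le2\Vert g\Vert_r/\delta$ and $\Vert dv\Vert\le2\Vert g'\Vert_r/\delta$. The bound follows from
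\[
[g,g'](y)-y=\big(u(z+v(z))-u(z)\big)-\big(v(z+u(z))-v(z)\big).
\]
The inverse $[g',g]$ is treated in the same way.
\end{proof}

Suppose from now on that $\Gamma$ is also identified with a subgroup of a non-trivial compact connected semisimple Lie group $H$. Let $\h=\h_1\oplus\dots\oplus\h_s$ be the decomposition of its Lie algebra into simple ideals. Give each ideal an $\Ad$-invariant Euclidean norm, and let $|\xi|$ be the largest norm of a component of $\xi$.

An element can be much closer to the identity in one factor than in another, so each factor needs its own scale. A \emph{scale} is a vector $t=(t_1,\dots,t_s)$ of positive numbers. It acts on $\h$ by multiplying $\h_i$ by $t_i$. Scales are multiplied coordinatewise, and $|t|=\max t_i$. The Campbell--Hausdorff formula, applied in each factor, gives
\begin{align}
\exp(t\zeta_1)\cdots\exp(t\zeta_L)&=\exp\Big(t\big(\textstyle\sum_k\zeta_k+O(L^2\lambda^2|t|)\big)\Big),\label{eq:prod}\\
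[\exp(t\zeta),\exp(t'\zeta')]&=\exp\Big(tt'\big([\zeta,\zeta']+O(|t|+|t'|)\big)\Big).\label{eq:comm}
\end{align}
In the first formula $|\zeta_k|\le\lambda$ and $L\lambda|t|$ is small. In the second, $|\zeta|,|\zeta'|\le2$ and $|t|,|t'|$ are small.

\begin{definition}
Let $\kappa\ge1$. A family $(\zeta_k)$ of at most $\kappa$ vectors of $\h$ is \emph{$\kappa$-spanning} if $|\zeta_k|\le\kappa$ for all $k$, and every $\zeta$ with $|\zeta|\le1$ can be written as $\sum x_k\zeta_k$ with real $|x_k|\le\kappa$. A \emph{$\kappa$-frame at scale $t$} is a family of elements $g_k=\exp(t\zeta_k)$ of $\Gamma$, where $(\zeta_k)$ is $\kappa$-spanning. Its \emph{size} on $\B_r$ is $\max_k\Vert g_k\Vert_r$.
\end{definition}

\begin{lemma}\label{lem:round}
There is a constant $C_\kappa$ with the following property. Let $M\ge1$, and consider a $\kappa$-frame at a scale $t$ with $|t|\le1/(C_\kappa M^2)$. For every $\zeta$ with $|\zeta|\le M$, some product of at most $C_\kappa M$ elements of the frame and their inverses equals $\exp(t\zeta')$, with $|\zeta'-\zeta|\le C_\kappa$.
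\end{lemma}

\begin{proof}
Write $\zeta=\sum x_k\zeta_k$ with $|x_k|\le\kappa M$. Round each $x_k$ to an integer $n_k$, and take $\prod g_k^{n_k}$. There are at most $2\kappa^2M$ factors. The rounding error is at most $\kappa^2$, and the error in \eqref{eq:prod} is $O(\kappa^6M^2|t|)$.
\end{proof}

In the following proposition no relation is assumed between the scale of a frame and its size. This matters, because the sizes will be measured on a ball that sticks out of the Siegel domain.

\begin{proposition}\label{prop:SK}
For every $\kappa$ there is $\varepsilon>0$, depending only on $\kappa$ and $H$, such that the following holds. Suppose that $\Gamma$ contains a $\kappa$-frame at a scale $t$ with $|t|\le\varepsilon$, of size at most $\varepsilon$ on $\B_{3/4}$. Then there is a neighborhood $N$ of the identity in $H$ such that every $h\in N$ is the limit in $H$ of elements $\gamma_j\in\Gamma$ with $\Vert\gamma_j\Vert_{1/4}\le1/4$.
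\end{proposition}

\begin{proof}
Fix a basis $(\xi_k)$ of $\h$ with $|\xi_k|\le1$. Since $[\h,\h]=\h$, we may increase $\kappa$ so that every family close enough to $([\xi_k,\xi_l])_{k,l}$ is $\kappa$-spanning.

\smallskip\noindent\emph{The commutator of two frames.}
Let $\mathcal E,\mathcal E'$ be $\kappa$-frames at scales $t,t'$ with $|t|,|t'|\le\varepsilon$. Lemma \ref{lem:round}, applied to $\zeta=M\xi_k$, gives elements
\[
e_k=\exp\big(Mt(\xi_k+O(C_\kappa/M))\big),\qquad e'_l=\exp\big(Mt'(\xi_l+O(C_\kappa/M))\big).
\]
Fix $M$ large in terms of $\kappa$, and then take $\varepsilon$ small. By \eqref{eq:comm} the elements $[e_k,e'_l]$ form a $\kappa$-frame $\mathcal E*\mathcal E'$ at scale $M^2tt'$. By Lemma \ref{lem:ghys} there is a constant $C=C(\kappa)$ with the following property. If $\mathcal E,\mathcal E'$ have sizes $\eta,\eta'\le\delta/C$ on $\B_r$, then $\mathcal E*\mathcal E'$ has size at most $C\eta\eta'/\delta$ on $\B_{r-\delta}$.

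\smallskip\noindent\emph{Frames at all scales.}
Let $\mathcal E_1$ be the given frame. For $n\ge2$ put $\mathcal E_n=\mathcal E_p*\mathcal E_{p'}$, where $p=\lfloor n/2\rfloor$ and $p'=\lceil n/2\rceil$. The scale of $\mathcal E_n$ is $t^{(n)}=M^{-2}(M^2t)^n$. We may assume that $M^2\varepsilon\le1/2$, so that $|t^{(n)}|\le\varepsilon$ and $|t^{(n)}|\to0$.

Put $A=108C$ and $r_n=\frac12+\frac1{4n}$, and assume that $\varepsilon\le1/(2A)$. We claim that $\mathcal E_n$ has size at most $2^{-n}/(An)$ on $\B_{r_n}$. This is true for $n=1$. For $n\ge2$ we have $p'\ge p\ge n/3$, and $r_{p'}-r_n\ge\delta:=1/(12n)$. By induction $\mathcal E_p$ and $\mathcal E_{p'}$ have sizes at most $3/(An)\le\delta/C$ on $\B_{r_{p'}}$. So the size of $\mathcal E_n$ on $\B_{r_n}$ is at most
\[
12Cn\cdot\frac{9\cdot2^{-n}}{A^2n^2}=\frac{2^{-n}}{An}.
\]

\smallskip\noindent\emph{Successive approximation.}
The number $R=\max_it^{(n)}_i/t^{(n+1)}_i$ does not depend on $n$. Put $C'=C_\kappa+1$ and
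\[
N_n=\{\exp(t^{(n)}\zeta)\,:\,|\zeta|\le C'\}.
\]
An element $h\in N_n$ can be written as $\exp(t^{(n+1)}\zeta)$ with $|\zeta|\le C'R$. For large $n$, Lemma \ref{lem:round} gives a product $g=\exp(t^{(n+1)}\zeta')$ of at most $L=C_\kappa C'R$ elements of $\mathcal E_{n+1}$ and their inverses, with $|\zeta'-\zeta|\le C_\kappa$. By \eqref{eq:prod} we have $g^{-1}h\in N_{n+1}$, again for large $n$.

Starting from $h\in N_{n_0}$ with $n_0$ large and repeating this step, we write $h$ as the limit in $H$ of products $g_{n_0}g_{n_0+1}\cdots g_j$. The norms on $\B_{1/2}$ of all the frame elements occurring in these products add up to at most $L\sum_{n>n_0}2^{-n}$. This is at most $1/4$ if $n_0$ is large. By Lemma \ref{lem:ghys}a we can take $N=N_{n_0}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first treat a special class of free groups, and then reduce the general case to it.

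\subsection{Free groups}\label{sec:free}

\begin{proposition}\label{prop:free}
Let $\Gamma\subset\Aut(X)$ be a free group of rank two, with a Siegel domain $U\Subset X$ whose rotation group $H$ is connected and semisimple. Suppose that any two non-commuting elements of $\Gamma$ generate a dense subgroup of $H$. Then $\overline U$ is contained in the Fatou set of $\Gamma$.
\end{proposition}

\begin{proof}
Let $U'$ be the Fatou component containing $U$. By Corollary \ref{cor:component}a the group $H$ acts on $U'$. Given $x_n\in U$ converging to $x_\infty\in\overline U$, we must show that $x_\infty\in U'$.

\smallskip\noindent\emph{Step 1: a neutral measure.}
Choose a flag $y_n\in Y$ over $x_n$. Let $\hat\sigma_n$ be the image of the Haar measure of $H$ under $h\mapsto hy_n$. These measures are $\Gamma$-invariant, and they are carried by the compact part of $Y$ above $\overline U$. After passing to a subsequence they converge to a $\Gamma$-invariant probability measure. By Lemma \ref{lem:flags}, its projection $\sigma$ is neutral.

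Put $D=\dim\h$, and apply Proposition \ref{prop:nearid} with $\eta=1/(256D)$. We get a chart centered at a point of $\supp(\sigma)\subset\overline U$, and non-commuting elements $g_1,g_2$ with $\Vert g_i\Vert_1\le\eta$. Every ball around the center of the chart meets $U$.

\smallskip\noindent\emph{Step 2: small elements.}
Put $a_0=g_1$, $b_0=g_2$, and
\[
a_{j+1}=[a_j,b_j],\qquad b_{j+1}=[a_j,b_j^{-1}].
\]
Two non-commuting elements $a,b$ of a free group generate a free group of rank two, in which $[a,b]$ and $[a,b^{-1}]$ do not commute. By induction $a_j$ and $b_j$ do not commute, and in particular $a_j\neq\id$.

Lemma \ref{lem:ghys}b with $\delta=2^{-j}/16$ shows inductively that $a_j$ and $b_j$ have norm at most $4^{-j}\eta$ on the ball of radius $(7+2^{-j})/8$. So $a_j\to\id$ on $\B_{7/8}$. This ball meets $U$, so the identity is the only limit point of $(a_j)$ in the compact group $H$. For large $j$ we can write $a_j=\exp(\xi^{(j)})$ with $\xi^{(j)}\to0$.

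No component of $\xi^{(j)}$ is zero. Otherwise $a_j$ would lie in the kernel of the adjoint action of $\Gamma$ on some $\h_i$. A non-trivial normal subgroup of $\Gamma$ is non-abelian, so this kernel would be dense in $H$, which is absurd. Hence $\xi^{(j)}=t^{(j)}\zeta^{(j)}$, where $|t^{(j)}|\to0$ and $\zeta^{(j)}$ belongs to the compact set $\Sigma$ of vectors all of whose components have norm one.

\smallskip\noindent\emph{Step 3: a frame.}
Let $\mathcal W_k$ be the set of words of length at most $k$ in $g_1^{\pm1},g_2^{\pm1}$. For $\zeta\in\Sigma$, the spans of the sets $\Ad(\mathcal W_k)\zeta$ increase with $k$ and stabilize for some $k\le D$. The final span is invariant under the group generated by $g_1$ and $g_2$, which is dense in $H$. So it is an ideal. It projects non-trivially to each $\h_i$, and therefore equals $\h$.

By compactness of $\Sigma$ there is a single $\kappa$ such that the family $\Ad(\mathcal W_D)\zeta$ is $\kappa$-spanning for all $\zeta\in\Sigma$. The conjugates $wa_jw^{-1}$, $w\in\mathcal W_D$, thus form a $\kappa$-frame at scale $t^{(j)}$, with $\kappa$ independent of $j$.

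We have $\Vert w\Vert_{7/8}\le D\eta=1/256$ and $wa_jw^{-1}=[w,a_j]a_j$. By Lemma \ref{lem:ghys}, the size of the frame on $\B_{3/4}$ is at most $2\Vert a_j\Vert_{7/8}$, which tends to $0$. For large $j$, Proposition \ref{prop:SK} applies. Let $N\subset H$ be the neighborhood it provides.

\smallskip\noindent\emph{Step 4: normality.}
Let $\gamma\in\Gamma\cap N$, and choose $\gamma_j\to\gamma$ in $H$ with $\Vert\gamma_j\Vert_{1/4}\le1/4$. By Montel's theorem a subsequence converges on $\B_{1/4}$. The limit agrees with $\gamma$ on the non-empty open set $U\cap\B_{1/4}$, and hence on all of $\B_{1/4}$. So every element of $\Gamma\cap N$ maps $\B_{1/4}$ into $\overline\B_{1/2}$.

Finitely many translates of $N$ by elements of $\Gamma$ cover $H$. It follows that $\Gamma$ is normal on $\B_{1/4}$, and so $\B_{1/4}\subset U'$.

The center of the chart lies in $\supp(\sigma)$. Hence for large $n$ the orbit $Hx_n$ meets $\B_{1/8}$. Then $x_n$ lies in $H\cdot\overline\B_{1/8}$, which is a compact subset of $U'$. Therefore $x_\infty\in U'$.
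\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\h'\subset\h$ be the set of elements whose vector field extends holomorphically to a neighborhood of $\overline U$. Since $\Gamma$ preserves $\overline U$, this subspace is invariant under $\Ad(\Gamma)$. By density it is an ideal. Write $\h=\h'\oplus\h''$, where $\h''$ is the complementary ideal. We claim that $\h''=0$.

Suppose not. Let $\pi$ be the adjoint representation of $H$ on $\h''$, and put $\Gamma_H=\Gamma\cap H$. The group $\pi(\Gamma_H)$ is dense in a non-trivial connected semisimple group, so it is not virtually solvable. By the Tits alternative \cite{Ti}, a linear group in characteristic zero that is not virtually solvable contains a non-abelian free subgroup. Lifting two generators, we see that $\Gamma_H$ contains a free subgroup of rank two on which $\pi$ is injective.

Among all such subgroups, choose one, $\Gamma_0$, whose closure $H_0$ has the least dimension. Any two non-commuting elements of $\Gamma_0$ generate another such subgroup. If they lie in the identity component of $H_0$, then by minimality they generate a dense subgroup of that component. We may therefore assume that $H_0$ is connected, and then any two non-commuting elements of $\Gamma_0$ generate a dense subgroup of $H_0$. Taking them in $[\Gamma_0,\Gamma_0]$ shows that $H_0=[H_0,H_0]$, so $H_0$ is semisimple.

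By Proposition \ref{prop:free}, the connected set $\overline U$ lies in a Fatou component of $\Gamma_0$. By Corollary \ref{cor:component}a the group $H_0$ acts on this component. So the Lie algebra of $H_0$ is contained in $\h'$, and $\pi(H_0)$ is trivial. This contradicts the injectivity of $\pi$ on $\Gamma_0$, and the claim is proved.

Thus all the vector fields of $\h$ extend to a neighborhood of the compact set $\overline U$. Choose a compact neighborhood $Q$ of $0$ in $\h$ and a connected open set $V\supset\overline U$, such that the time-one maps $\exp(\xi)$, $\xi\in Q$, are defined on $V$ and depend continuously on $\xi$. Cover $H$ by finitely many sets $\gamma_i\exp(Q)$ with $\gamma_i\in\Gamma_H$. Each element of $\Gamma_H$ equals some $\gamma_i\circ\exp(\xi)$ on $U$, and hence on $V$. So $\Gamma_H$ is normal on $V$.

We have shown that $\overline U$ is contained in a Fatou component $U'$ of $\Gamma_H$. By Corollary \ref{cor:component}a, the group $H$ acts on $U'$. This is the first assertion.

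If $X$ is compact, then $U'$ is itself a relatively compact Siegel domain of $\Gamma_H$, with rotation group $H$. Applying what we just proved to $\Gamma_H$ and $U'$ gives $\overline{U'}\subset U'$. Since $X$ is connected, $U'=X$.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{cor:main}]
a. By Theorem \ref{thm:main} the connected group $H$ is contained in $\Aut^0(X)$. It contains the commutator subgroup of the finite index subgroup $\Gamma\cap K^0$.

b. Give $\h$ an $\Ad(K)$-invariant norm. By Theorem \ref{thm:main} there is $\delta>0$ such that the complex flows $\exp(z\xi)$ are defined near $\overline U$ for all $\xi\in\h$ and $z\in\C$ with $|\xi|\le1$ and $|z|\le\delta$. For $\gamma\in\Gamma$ we have on $U$
\[
\gamma\circ\exp(z\xi)=\exp\big(z\Ad(\gamma)\xi\big)\circ\gamma,
\]
because this holds for real $z$ and both sides are holomorphic in $z$. As $\gamma$ varies, the right-hand sides form a normal family on $U$. So $\exp(z\xi)(U)$ lies in the Fatou set, and by connectedness it lies in $U$.

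The complex flow of $\xi$ on $U$ is therefore defined for all time. Its orbits are entire curves in a relatively compact subset of a Stein manifold, so they are constant. Hence $H$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
By Yau's theorem $X$ carries a Ricci-flat K\"ahler metric. The normalized volume form of such a metric does not depend on the metric, so it is preserved by $\Aut(X)$. By Bochner's principle all holomorphic vector fields on $X$ are parallel, and so they commute. See \cite{Be} for these facts.

Suppose that a semigroup $S\subset\Aut(X)$ has non-empty Fatou set, and let $\Gamma$ be the group it generates. By Corollary \ref{cor:component}b, a finite index subgroup of $\Gamma$ has a Siegel domain. By Theorem \ref{thm:main}, the semisimple part $H$ of its rotation group acts on $X$. Its Lie algebra is then both semisimple and abelian, so $H$ is trivial and $\Gamma$ is virtually abelian.

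This proves the first assertion. It also shows that $S_\nu$ has empty Fatou set under the hypothesis of the second assertion, which now follows from Lemma \ref{lem:random}.
\end{proof}

\begin{example}
Let $\Gamma$ be a group of polynomial automorphisms of $\C^2$ that contains a H\'enon map $f$, and let $E$ be the set of points with bounded $\Gamma$-orbit. This invariant set is bounded, since the points with bounded two-sided $f$-orbit form a compact set. Its interior is the Fatou set of $\Gamma$. Suppose that the interior is non-empty. Then the constant Jacobians of the elements of $\Gamma$ have modulus one, and Corollaries \ref{cor:component}b and \ref{cor:main}b show that $\Gamma$ is virtually abelian. So two H\'enon maps that generate a free group never have a common Siegel domain.
\end{example}

\begin{example}
Theorem \ref{thm:main} cannot be improved from $H$ to $K^0$. Let $f$ be one of the automorphisms of \cite{Mc}, acting on a K3 surface $X_0$ with a Siegel disk $\Delta$. Let $\Gamma_0$ be a dense subgroup of $SO(3)\subset\Aut(\mathbb P^1)$. The group $\Gamma_0\times\langle f\rangle$ acts on $\mathbb P^1\times X_0$ with Siegel domain $\mathbb P^1\times\Delta$. Here $K^0$ is the product of $SO(3)$ and a torus of positive dimension. The torus does not act on $X_0$, which has no holomorphic vector fields.
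\end{example}

\section{Discussion of formally linearizable germs}\label{sec:local}

At a fixed point, elements close to the identity can be obtained by rescaling, and Proposition \ref{prop:SK} applies directly.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\hat\varphi$ be an invertible formal series with $g=\hat\varphi\circ dg(0)\circ\hat\varphi^{-1}$ for all $g\in\Gamma$. The map $g\mapsto dg(0)$ identifies $\Gamma$ with a dense subgroup of $K$. For $k\in K$ put $\Phi_k=\hat\varphi\circ k\circ\hat\varphi^{-1}$. The coefficients of this formal series depend continuously on $k$.

We claim that the series $\Phi_k$ converge and are uniformly bounded on a common ball. This is clear if $K$ is finite, so assume that $H=K^0$ is non-trivial. Fix a basis of $\h$, and choose $\kappa$ so that all nearby bases are $\kappa$-spanning. By density, $\Gamma\cap H$ contains a $\kappa$-frame at scale $(\tau,\dots,\tau)$ for every small $\tau>0$. The differentials of its elements are $O(\tau)$-close to the identity. After conjugating $\Gamma$ by a homothety, the frame therefore has size $O(\tau)$ on $\B_{3/4}$.

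For small $\tau$, Proposition \ref{prop:SK} gives a neighborhood $N$ of the identity in $H$. Let $h\in N$, and let $\gamma_j\to h$ be as in that proposition. A subsequence converges on $\B_{1/4}$ to a map with values in $\overline\B_{1/2}$, whose Taylor series is $\Phi_h$. By the Schwarz lemma $|\Phi_h(z)|\le2|z|$. Covering $K$ by finitely many translates of $N$ by elements of $\Gamma$ proves the claim.

Bochner's average $\psi=\int_Kk^{-1}\circ\Phi_k\,dk$ is now a holomorphic germ tangent to the identity. By invariance of the Haar measure, $\psi\circ g=dg(0)\circ\psi$ for all $g\in\Gamma$.
\end{proof}

Combining the local and the global theorem gives a purely formal obstruction.

\begin{corollary}
Let $X$ be compact and let $\Gamma\subset\Aut(X)$ fix a point $p$. Suppose that $\Gamma$ is formally linearizable at $p$, with unitary differentials. Then the image of $\Gamma$ in $\Aut(X)/\Aut^0(X)$ is virtually abelian.
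\end{corollary}

\begin{proof}
Identify $\Gamma$ with its group of differentials at $p$. Let $K$ be its closure and put $H=[K^0,K^0]$. By Theorem \ref{thm:local} the group $\Gamma\cap H$ is linearizable, so it has a Siegel domain with rotation group $H$. By Theorem \ref{thm:main} it is contained in $\Aut^0(X)$. It also contains the commutator subgroup of $\Gamma\cap K^0$.
\end{proof}

Two natural questions are not answered here. Invertibility was essential in Proposition \ref{prop:free}, where we followed words in the generators and their inverses on a ball that crosses $\partial U$.

\medskip
\noindent\textbf{Problem.} \emph{Can two endomorphisms of $\mathbb P^m$ of degree at least two have a common Siegel domain on which they generate a non-abelian free group?}
\medskip

Theorem \ref{thm:CY} excludes stability on open sets. It does not exclude subexponential growth of derivatives on a set of positive volume, although Proposition \ref{prop:nearid} still produces elements close to the identity in that case.

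\medskip
\noindent\textbf{Problem.} \emph{Does the simple random walk on a free group of rank two of K3 automorphisms always have a positive Lyapunov exponent almost everywhere with respect to volume?}

\end{document}
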